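# Second order behavior of semidefinite programs with Wigner costs. Application to the Max-Cut relaxation of almost all graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** The maximization of $\langle W,X\rangle$ over $N\times N$ correlation matrices $X$ is studied for a Wigner matrix $W$ whose entries follow an arbitrary bounded law. Every solution is shown to be asymptotic, in Frobenius norm, to an explicit function of $W$, and to have rank asymptotic to $\frac52(4N/15\pi)^{2/5}\approx0.932\,N^{2/5}$. The same rank is then obtained for the Goemans–Williamson relaxation of Max-Cut on a uniformly random graph, together with a three-term expansion of its value.

## 1. Introduction

The relaxation of Max-Cut due to Goemans and Williamson (1995) is a program of the form
$$\mathrm{SDP}(M)=\max_{X\in\mathcal E_N}\langle M,X\rangle,\qquad \mathcal E_N=\{X\succeq0:\ X_{ii}=1,\ 1\le i\le N\}.$$
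Some solution always has rank at most $\sqrt{2N}$ (Barvinok, 1995; Pataki, 1998), a fact on which the factorized algorithms of Burer and Monteiro (2003) rest. For typical costs the rank is expected to be much smaller. Reading the program as a spin glass with infinitely many spin components, Hastings (2000) predicted the order $N^{2/5}$; see also Aspelmeier and Moore (2004). On the rigorous side, Montanari and Sen (2016) obtained the leading order of the value for Gaussian matrices and for random graphs of large degree. Recently, Bhardwaj and Narayanan (2026) proved that the solutions for dense random graphs have at least polynomially growing rank, by separating the best low rank value from the optimum. To our knowledge, the exponent has not been determined for random graphs, nor has the exponent $1/2$ in the upper bound been lowered.

Such costs present two difficulties. Their eigenvectors are not Haar distributed. Moreover, comparison with a Gaussian model transfers optimal values, whereas the rank counts eigenvalues of any size. One has to work with the Lagrange multipliers $d_1,\dots,d_N$ of the diagonal constraints, which depend implicitly on the whole matrix.

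Couillet, Kammoun and Pascal (2016) met a similar obstacle with the implicit weights of robust estimators of scatter. They replace each weight by an explicit leave-one-out quadratic form, rather than by its limit, and then gain accuracy by averaging over the index. We carry this idea over to the multipliers $d_i$. These fluctuate around $2$ at order $N^{-1/5}$, while the rank is decided at order $N^{-2/5}$. An averaging estimate that holds uniformly over all weight vectors (Lemma 1) bridges the two scales. This gives the solution and its rank for Wigner costs, and then for Max-Cut.

The results are stated in Section 2 and proved in Section 3. The averaging estimate is proved in the appendix.

*Notations:* $|\cdot|$ is the Euclidean norm, $\|\cdot\|$ the spectral norm and $\circ$ the entrywise product. For $u\in\mathbb R^N$, $[u]$ is the diagonal matrix with diagonal $u$, $\bar u=\frac1N\sum u_j$, and $\|u\|_2^2=\frac1N\sum u_j^2$. The constants $c,C$ may depend on the entry law.

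## 2. Main Results

**Assumption 1.** $W$ is symmetric with $W_{ij}=\xi_{ij}/\sqrt N$, where the $\xi_{ij}$, $i\le j$, are independent copies of a fixed bounded variable with mean $0$ and variance $1$.

The diagonal of $W$ does not affect the maximizers. Put
$$\kappa=\Big(\frac{15\pi}{4N}\Big)^{2/5},\qquad k=\frac5{2\kappa}.$$

### 2.1. Theoretical Results

**Theorem 1 (Value and solution).** *Under Assumption 1, as $N\to\infty$:*

1. $\mathrm{SDP}(W)=2N-(\frac57+o_P(1))\kappa N$.
2. *Uniformly over all $X\in\mathcal E_N$ with $\langle W,X\rangle\ge\mathrm{SDP}(W)-N^{1/25}$,*
$$\big\|X-N\big(W-(2-\kappa)I\big)_+\big\|_F=o_P(N^{4/5}).$$

The approximating matrix has Frobenius norm of order $N^{4/5}$. Its rank is asymptotic to $k$, but closeness in norm only bounds the rank of $X$ from below. The next result includes the upper bound.

**Theorem 2 (Rank).** *Under Assumption 1, for every $\alpha>0$, with probability tending to one, every solution of $\mathrm{SDP}(W)$ has rank between $(1-\alpha)k$ and $(1+\alpha)k$.*

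The constants can be understood as follows. Give weights $p_j$, summing to one, to the eigenvectors of $W$. Making the diagonal of the resulting matrix constant costs $\frac12\sum p_j^2$. The total loss $\sum(2-\lambda_j(W))p_j+\frac12\sum p_j^2$ is smallest at $p_j=(\lambda_j(W)-2+\kappa)_+$.

### 2.2. Application to Max-Cut

For a graph $\mathsf G$ on $N$ vertices, let $\mathrm{GW}(\mathsf G)=\max_{X\in\mathcal E_N}\sum_{\{i,j\}\in\mathsf G}\frac12(1-X_{ij})$.

**Theorem 3 (Almost all graphs).** *Let $\mathsf G\sim G(N,1/2)$. For every $\alpha>0$, with probability tending to one, every solution of $\mathrm{GW}(\mathsf G)$ has rank between $(1-\alpha)k$ and $(1+\alpha)k$. Moreover*
$$\mathrm{GW}(\mathsf G)=\frac{N^2}8+\frac{N^{3/2}}4-\Big(\frac5{56}\Big(\frac{15\pi}4\Big)^{2/5}+o_P(1)\Big)N^{11/10}.$$

Thus $k$ is the sharp threshold for the number of columns that a factorization $X=\Sigma\Sigma^T$ needs in order to reach the optimum. The passage from Theorem 2 to Theorem 3 uses a sign symmetry, and other edge probabilities are not treated.

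## 3. Proof

We first fix conventions and recall the standard tools.

Let $\varepsilon=N^{-2/5}$ and $L=N^\tau$. An event is *overwhelming* if it fails with probability $O(N^{-D})$ for every $D$. We write $A\prec B$ if, for every $\gamma>0$, $|A|\le N^\gamma B$ overwhelmingly. We write $A\lesssim B$ if $|A|\le L^CB$ overwhelmingly, with $C$ absolute. The constant $\tau>0$ is so small that every such $L^C$ is below $N^{1/1000}$. A bound $\lesssim$ whose terms do not involve $L$ implies $\prec$.

*Duality.* For a cost $M$ there is $d\in\mathbb R^N$ such that $S=[d]-M\succeq0$, $\sum d_j=\mathrm{SDP}(M)$, and $S\Sigma=0$ for every solution $X=\Sigma\Sigma^T$. Denoting rows by $\sigma_j$ and $Y_j$, we therefore have, for every $Y$,
$$\langle M,(\Sigma+Y)(\Sigma+Y)^T\rangle=\sum_jd_j|\sigma_j+Y_j|^2-\langle Y,SY\rangle.\tag1$$

*Concentration* (see Vershynin, 2018). A convex $1$-Lipschitz function of the $\xi_{ij}$ deviates from its mean by $t$ with probability at most $Ce^{-ct^2}$. If $\xi$ has independent standardized sub-Gaussian coordinates, the Hanson–Wright inequality gives
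$$\mathbb P(|\xi^TB\xi-\operatorname{tr}B|>t)\le2\exp\big(-c\min(t^2/\|B\|_F^2,\,t/\|B\|)\big).$$

*Local law.* Let $H=2I-W$, $H_+=H+2\varepsilon I$ and $G(z)=(H+z)^{-1}$. Let $m(z)$ be the semicircular limit of $\frac1N\operatorname{tr}G(z)$, so that $1/m=2+z-m$ and $m=1+O(|z|^{1/2})$. Put $\eta(z)=\operatorname{dist}(z,\mathbb R_-)$, $\Psi=N^{-1/2}\eta^{-1/4}$ and
$$\mathcal Z=\{z:\ \eta\ge L^{-2}\varepsilon,\ |z|\le\min(L^4\eta,20)\}.$$
By Bloemendal et al. (2014, Section 2.2), the $j$-th eigenvalue of $W$ is within $O_\prec(N^{-2/3}\min(j,N+1-j)^{-1/3})$ of its semicircular quantile (*rigidity*), and, uniformly on $\mathcal Z$,
$$G_{jl}-m\delta_{jl}\lesssim\Psi,\qquad \tfrac1N\operatorname{tr}G-m\lesssim(N\eta)^{-1}.\tag2$$
In particular $H\succeq-N^{-3/5}$ overwhelmingly. For *dyadic* $x\in\{\varepsilon,2\varepsilon,4\varepsilon,\dots\}$, let $P_x$ be the spectral projection of $H_+$ on $[x,2x)$. Its rank is at most $CNx^{3/2}$.

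A superscript $(i)$ means that row and column $i$ of $W$ are removed; the resulting objects are padded with zeros. This minor is within $O(1/N)$ in norm of a Wigner matrix, so our estimates apply to it too. Let $w$ be the $i$-th column of $W$ without its diagonal entry, $\mathbb E_i$ the expectation over that column including its diagonal entry, and $y=y(z)=G^{(i)}w$. The Schur complement formula and (2) give
$$g:=Ge_i=G_{ii}(e_i+y),\qquad G=G^{(i)}+gg^T/G_{ii},\qquad y_j\lesssim\Psi,\tag3$$
$$G_{ii}-\tfrac1N\operatorname{tr}G-m^2\big(W_{ii}+w^TG^{(i)}w-\tfrac1N\operatorname{tr}G^{(i)}\big)\lesssim\Psi^2.\tag4$$

As a map $\ell^2\to\ell^4$, $G^{(i)}$ has norm at most $(\|G^{(i)}\|\max_j|G^{(i)}e_j|)^{1/2}\lesssim\eta^{-5/8}$. Convex concentration thus gives, for the unnormalized $\ell^4$ norm,
$$|y|_4-\mathbb E_i|y|_4\lesssim N^{-1/10}(N\eta)^{-1/4}.\tag5$$
For real $z=\eta\in[\varepsilon,1]$ we deduce from (2)–(5) that, overwhelmingly,
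$$w^Ty\ge1-C\sqrt\eta,\qquad |y|^2\le C\eta^{-1/2},\qquad\|y\circ y\|_2\le C/(N\sqrt\eta).\tag6$$

Finally, let $f$ be supported in $[-3L\varepsilon,3L\varepsilon]$ with $|f^{(j)}|\le C_j(L/\varepsilon)^j$ for all $j\ge0$. The Helffer–Sjöstrand formula gives
$$f(H)=\int G(z)\,d\mu(z)+O(N^{-10}),\tag7$$
where $\mu$ is a deterministic complex measure of total variation $\lesssim\varepsilon$ on $\{z\in\mathcal Z:|z|\le5L\varepsilon\}$. On this set $\Psi\lesssim\varepsilon$.

*The explicit equivalents.* Let $q\ge0$ be a smoothing of $(\kappa-x)_+$ at scale $\varepsilon/L$, cut off between $-2\varepsilon$ and $-\varepsilon$. Define
$$\tilde\rho=q(H),\qquad\tilde X=N\tilde\rho,\qquad v_i=\tfrac12(\tilde X_{ii}-\operatorname{tr}\tilde\rho).$$
Then $\bar v=0$, and $2+v_i$ will be our substitute for $d_i$. The density of $H$ near $0$ is asymptotic to $\sqrt x/\pi$. By rigidity, up to factors $1+O(1/L)$,
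$$\operatorname{tr}\tilde\rho=1,\quad\langle H,\tilde\rho\rangle=\tfrac37\kappa,\quad\|\tilde\rho\|_F^2=\tfrac47\kappa,\quad\operatorname{tr}1_{H\le t\kappa}=t^{3/2}k\quad(t>0\text{ fixed}).\tag8$$
Write $\mathcal C(B)=N\sum_{j\ne l}B_{jl}w_jw_l$. Integrating (3) and (4) by means of (7), applied to $q/\varepsilon$, we get
$$2v_i-\mathcal C(\tilde\rho^{(i)})\lesssim N^{-3/10},\qquad\mathbb E_iv_i\lesssim\varepsilon^{3/2},\qquad v_j-v_j^{(i)}\lesssim\varepsilon^{3/2}\ \ (j\neq i),\tag9$$
as well as $\|\tilde X-\tilde X^{(i)}\|_F\lesssim N^{2/5}$. Consequently
$$\|v\|_\infty\prec\sqrt\varepsilon,\qquad\mathbb E\|v\|_2^2=\tfrac27\kappa\,(1+O(1/L)).\tag{10}$$

### 3.1. Uniform bounds on diagonal perturbations

The following estimates hold for all weight vectors at once, so they apply to weights that depend on $W$. Let $\Pi$ be the projection on $\mathbf 1^\perp$.

**Lemma 1 (Averaging).** *For $z,z'\in\mathcal Z$ with $\eta=\eta(z)\le\eta'=\eta(z')$,*
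$$\big\|\Pi\big(G(z)\circ G(z')-m(z)m(z')I\big)\Pi\big\|\lesssim N^{-1/5}(\varepsilon/\eta')^{1/4}.$$

The proof is in the appendix. Note that $\|G[u]G'\|_F^2=u^T(|G|^2\circ|G'|^2)u$, and that
$$|G(z)|^2\preceq L^C\eta^{-1}|\operatorname{Im}G(\mathrm i\eta)|,\qquad P_x\preceq5x|\operatorname{Im}G(\mathrm ix)|.$$
Hence, for all $u\perp\mathbf1$ and dyadic $x\le x'$,
$$\|G(z)[u]G(z')\|_F\lesssim N^{4/5}\|u\|_2,\tag{11}$$
$$\frac{\|P_x[u]P_{x'}\|_F^2}{xx'}\prec N\|u\|_2^2\Big(\sqrt{xx'}+N^{-1/5}(\varepsilon/x')^{1/4}\Big).\tag{12}$$
Summing (12) over the blocks, we obtain for arbitrary $u$
$$\|H_+^{-1/2}[u]H_+^{-1/2}\|_F^2\prec N\|u\|_2^2+N\bar u^2\varepsilon^{-1/2}.\tag{13}$$

**Lemma 2.** *Overwhelmingly, every set $J$ of $pN$ indices satisfies $[1_J]\preceq C(H_++p\log(e/p))$. Consequently, for every $f\in\mathbb R_+^N$,*
$$[f]\preceq C\|f\|_\infty H_++C\|f\|_2I.\tag{14}$$

*Proof.* Put $\eta=2\varepsilon+C_1p\log(e/p)$ with $C_1$ large. The claim is trivial unless $\eta\le1$. Let $G_0=(2+\eta-W_{J^cJ^c})^{-1}$. On one overwhelming event, interlacing gives $\|G_0\|\le2/\eta$ and $\frac1N\operatorname{tr}G_0\le1.1$ for all $J$.

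Condition on a minor with these properties, and fix a unit $u\in\mathbb R^J$. By Hanson–Wright, $u^TW_{JJ^c}G_0W_{J^cJ}u\le1.2$ except with probability $2e^{-cN\eta}$. Also $|u^TW_{JJ}u|\le0.1$ except with probability $2e^{-cN}$. A union bound over $J$ and a net of vectors $u$ costs a factor $e^{CNp\log(e/p)}$. It yields $W_{JJ}+W_{JJ^c}G_0W_{J^cJ}\preceq\frac32$, and so $H+\eta\succeq\frac12[1_J]$.

For (14), integrate over the level sets $\{f>t\}$, whose density is at most $\min(1,\|f\|_2^2/t^2)$. ∎

**Lemma 3.** *Let $\ell(u)=1+\frac1N\sum_j(1-u_j)^{-1}+N^{-1/7}$. Overwhelmingly:*

1. *For every $u\in[-\frac12,\frac12]^N$, at most $N^{1/3}$ eigenvalues of $W+[u]$ exceed $\ell(u)$.*
2. *For every $\rho\succeq0$ with $\operatorname{tr}\rho\le1$,*
$$\tfrac1N\sum_j|N\rho_{jj}-\operatorname{tr}\rho|\le C\big(\langle H_+,\rho\rangle+\|\rho\|_F+N^{-1/7}\big)^{1/2}.$$

*Proof.* Fix $u$. For the GOE, the Sudakov–Fernique inequality bounds $\mathbb E\lambda_{\max}(W+[u])$ by
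$$\mathbb E\max_{|b|=1}\big(2N^{-1/2}\zeta^Tb+b^T[u]b\big)\le1+\tfrac1N\sum_j(1-u_j)^{-1},$$
where $\zeta$ is standard Gaussian. By Brailovskaya and van Handel (2024, Corollary 2.7), for deterministic $W_0$, the quantity $\mathbb E\|W_0+W\|$ changes by $O(N^{-1/6}\log N)$ when the entries are made Gaussian. Take $W_0=[u]+10I$. It follows that
$$\max\{\langle W+[u]-\ell(u)+\tfrac12N^{-1/7},\rho\rangle:\ \rho\succeq0,\ \operatorname{tr}\rho\le1,\ \|\rho\|_F\le r\}$$
has median $0$. This function of the $\xi_{ij}$ is convex and $Cr/\sqrt N$-Lipschitz. It therefore exceeds $t$ with probability at most $Ce^{-cNt^2/r^2}$.

For item 1, take $r=N^{-1/6}$, $t=\frac14N^{-1/7}$ and a $1/N$-net of the cube, and test on normalized projections. For item 2, take $u\in\{\pm\theta\}^N$ and $t=Cr$, with $\theta,r\ge1/N$ powers of two. This gives
$$\frac\theta N\sum_j|N\rho_{jj}-\operatorname{tr}\rho|\le\langle H_+,\rho\rangle+2\theta^2+N^{-1/7}+Cr,$$
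and we optimize over $\theta\le\frac12$. ∎

### 3.2. Multiplier equivalence

**Lemma 4.** *There is a matrix $\hat\Sigma$ with unit rows such that*
$$\tfrac1N\langle\hat\Sigma,H\hat\Sigma\rangle\le\tfrac37\kappa+\|v\|_2^2+O_\prec(\varepsilon L^{-1/2}),\qquad\tfrac1N\|(H+[v])\hat\Sigma\|_F^2\prec\varepsilon/L.$$

*Proof.* We add a first order correction to a spectral construction in the spirit of Montanari and Sen (2016). Let $\Sigma_0=\tilde X^{1/2}$, $\Gamma=\operatorname{Re}G(\mathrm i/L)$, $Y=\Gamma[v]\Sigma_0$ and $\Sigma_1=\Sigma_0-Y$. Lemma 1 and (7) give
$$\big\|(G(\mathrm i/L)\circ\tilde X)v-v\big\|_2\prec\sqrt{\varepsilon/L}.\tag{15}$$
Here the component along $\mathbf1$, which Lemma 1 does not cover, is $\operatorname{tr}(G(\mathrm i/L)\tilde\rho[v])\lesssim\varepsilon^{3/2}$.

Next we bound the rows of $Y$. Take $G=G(\mathrm i\varepsilon)$ and $G'=G(\pm\mathrm i/L)$. By (3),
$$G[v]G'e_i=G'_{ii}G^{(i)}[v^{(i)}]y'+G'_{ii}G^{(i)}[v-v^{(i)}]y'+g\,g^T[v]g'/G_{ii}.$$
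The three terms have norm $\lesssim1$, respectively by Hanson–Wright, by (9), and because $|g|^2\lesssim\varepsilon^{-1/2}$. Since $\tilde X\preceq CN\varepsilon^3|G|^2$, we get $|Y_i|^2\lesssim\sqrt\varepsilon$. Also $\frac1N\|Y\|_F^2\lesssim\varepsilon$, so $\frac1N\sum|Y_i|^4\lesssim\varepsilon^{3/2}$.

The squared norm of row $i$ of $\Sigma_1$ is
$$\operatorname{tr}\tilde\rho+2v_i-2((\Gamma\circ\tilde X)v)_i+|Y_i|^2.$$
Let $\hat\Sigma$ be $\Sigma_1$ with normalized rows. By (15),
$$\tfrac1N\|\hat\Sigma-(\operatorname{tr}\tilde\rho)^{-1/2}\Sigma_1\|_F^2\prec\varepsilon/L.$$
As $H+N^{-1/2}\succeq0$, it is now enough to prove both claims for $\Sigma_1$. We have
$$\|H\Sigma_0\|_F^2\le CN\varepsilon^2,\qquad \Gamma H\Gamma\preceq\Gamma+N^{-1/2},\qquad (I-H\Gamma)^2\preceq L^{-1}|\operatorname{Im}G(\mathrm i/L)|.$$
The first claim follows from (8) and the real part of (15). The second follows from the imaginary part of (15) and the identity $(H+[v])\Sigma_1=H\Sigma_0+(I-H\Gamma)[v]\Sigma_0-[v]Y$. ∎

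Consider a cost $W+E$ with $E$ symmetric and $\|E\|\le N^{-1/2}$. Let $X=N\rho$ be a solution, and put $a=d-2\cdot\mathbf1$. Then $\bar a=-\langle H-E,\rho\rangle$ and $[a]\Sigma=(E-H)\Sigma$. Lemma 4 therefore gives
$$|\bar a|+\|a\|_2^2\le C\langle H_+,\rho\rangle\prec\varepsilon.\tag{16}$$
Lemmas 1 and 4 and the bound (16) also hold, with the same proofs, for Gaussian $\xi_{ij}$.

**Lemma 5.** *For some $c>0$, overwhelmingly, $\mathrm{SDP}(W)\le N(2-\frac57\kappa+N^{-c}\varepsilon)$.*

*Proof. Step 1: Gaussian entries.* The diagonal changes the value by $O_\prec(1)$, so we may take a GOE matrix. Condition on its eigenvalues. In an eigenbasis $(U_1,U_2)$ write $H=\operatorname{diag}(H_1,H_2)$, where $H_1$ contains the $K\lesssim k$ eigenvalues below $L\varepsilon$. We may take $U_1=Z(Z^TZ)^{-1/2}$, where $Z$ has independent standard Gaussian rows $z_j$.

Put $Q=(\kappa-H_1)_+$ and $u_j=\frac12(z_j^TQz_j-\operatorname{tr}Q)$. Then $\|u\|_\infty\prec\sqrt\varepsilon$, $\bar u\prec N^{-7/10}$, and
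$$\mathbb E\,u_jz_jz_j^T=Q,\qquad\mathbb E\,u_j^2z_jz_j^T=\tfrac12\|Q\|_F^2I+2Q^2.$$
By the matrix Bernstein inequality, the corresponding empirical means deviate in norm by $O_\prec(\sqrt{\varepsilon K/N})$ and $O_\prec(\varepsilon\sqrt{K/N})$, and $\|Z^TZ/N-I\|\prec\sqrt{K/N}$. With $V_{rs}=U_r^T[u]U_s$, this gives
$$\|V_{11}-Q\|\le\varepsilon/L,\qquad\|V_{21}\|^2\le\|U_1^T[u]^2U_1\|\le\tfrac27\kappa+C\varepsilon/L.$$

Given $Z$, the matrix $U_2$ is a Haar basis of the complement of $U_1$. The normalized trace of $V_{22}$ is $O_\prec(N^{-7/10})$. Concentration on the orthogonal group and a net show that the dyadic block $(x,x')$, $x\le x'$, of $V_{22}$ has norm $O_\prec(\sqrt\varepsilon\,x'^{3/4})$. Hence $\|H_2^{-1/2}V_{22}H_2^{-1/2}\|\prec L^{-1/2}$.

The range of $V_{21}$ is uniformly distributed and has dimension at most $K$. The same argument gives
$$\|H_2^{-1/2}V_{21}\|\le\Big(\big(\tfrac{\operatorname{tr}H_2^{-1}}{N-K}\big)^{1/2}+O_\prec\big(\sqrt{K/(NL\varepsilon)}\big)\Big)\|V_{21}\|\le(1+1/L)\|V_{21}\|.$$
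Since $H_1+Q\succeq\kappa$, a Schur complement yields $H+[u]\succeq\frac57\kappa-O_\prec(\varepsilon L^{-1/2})$. Pairing this with $X\in\mathcal E_N$ proves the Gaussian case.

*Step 2: smoothing.* For $T=N^{-1/30}$ let $F_T=\max_{\mathcal E_N}(\langle W,X\rangle+T\log\det X)$. We claim that, for both entry laws,
$$F_T=\mathrm{SDP}(W)+T(N\log T-N-\log\det H_+)+O_\prec(TN\varepsilon).\tag{17}$$

For the upper bound, put $S_1=S+I/N$. On $\mathcal E_N$ we have $\langle W,X\rangle=\mathrm{SDP}(W)+1-\langle S_1,X\rangle$. Maximizing over all $X\succ0$ gives
$$F_T\le\mathrm{SDP}(W)+1+T(N\log T-N-\log\det S_1).$$
Write $S_1=H_+^{1/2}(I+B)H_+^{1/2}$. Since $(H_+^{-1})_{jj}=1+O(\sqrt\varepsilon)$, (13) and (16) give $|\operatorname{tr}B|+\|B\|_F^2\prec N\varepsilon$. Since $I+B\succeq1/(5N)$, we have $\log\det(I+B)\ge\operatorname{tr}B-C\|B\|_F^2\log N$. The upper bound follows.

For the lower bound, let $X_*$ be a solution and take $X=TH_+^{-1}+[b]X_*[b]$, with $b_j=(1-T(H_+^{-1})_{jj})^{1/2}$. Then $\log\det X\ge\log\det(TH_+^{-1})$. As $SX_*=0$,
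$$\mathrm{SDP}(W)-\langle W,X\rangle\le T(N+\operatorname{tr}B)+\sum_j(d_j+3)(b_j-\sqrt{1-T})^2=TN+O_\prec(TN\varepsilon).$$
This proves (17). By rigidity, $\log\det H_+$ is the same for both laws up to $O_\prec(1)$.

*Step 3: replacement.* The maximizer of $F_T$ is $X=T(D-W)^{-1}$ with $D$ diagonal. Vary one entry of $W$, in the symmetric direction $E_0$, and put $M=X^{1/2}(E_0-\dot D)X^{1/2}$. Because $\dot X$ has zero diagonal, $M$ is orthogonal to every $X^{1/2}[u]X^{1/2}$. Thus
$$F_T''=T^{-1}\|M\|_F^2=T^{-1}\min_u\operatorname{tr}\big((X(E_0-[u]))^2\big)\le4/T.$$
Differentiating once more, $|F_T'''|=2T^{-2}|\operatorname{tr}M^3|\le16T^{-2}$. (This is the self-concordance bound of Nesterov and Nemirovskii, 1994.)

Lindeberg replacement of all entries by Gaussians therefore changes $\mathbb EF_T$ by $O(\sqrt N/T^2)=O(TN\varepsilon)$. Convex concentration gives $\mathrm{SDP}(W)-\mathbb E\,\mathrm{SDP}(W)\prec\sqrt N$. The lemma follows from (17) and Step 1. ∎

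**Proposition 1.** *There is $c>0$ such that, with $\delta=N^{-c}$ and probability tending to one, $|\|v\|_2^2-\frac27\kappa|\le\delta\varepsilon$ and, for all costs $W+E$ with $\|E\|\le N^{-1/2}$,*
$$|\bar a+\tfrac57\kappa|\le\delta\varepsilon,\qquad\tfrac1N\sum_j\min(|a_j-v_j|^2,|a_j-v_j|)\le\delta\varepsilon.$$
*In particular the quantities in (16) are at most $C\varepsilon$.*

*Proof.* Lemmas 4 and 5 give $\|v\|_2^2\ge\frac27\kappa-N^{-c}\varepsilon$ overwhelmingly. Together with (10) and Markov's inequality, this proves the first claim, after decreasing $c$. The two lemmas then determine $\bar a$ and give $\langle\hat\Sigma,S\hat\Sigma\rangle\le N^{1-c}\varepsilon$. Since $0\preceq S\preceq[d]+3I$,
$$\sum_j\frac{|(S\hat\Sigma)_j|^2}{d_j+3}\le\langle\hat\Sigma,S\hat\Sigma\rangle.$$
Now $S\hat\Sigma=[a-v]\hat\Sigma+(H+[v]-E)\hat\Sigma$, and $2\le d_j+3\le6+|a_j-v_j|$. The second bound of Lemma 4 concludes the proof. ∎

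This proves item 1 of Theorem 1.

### 3.3. Solution equivalence

We now compare $d_i$ with a second leave-one-out form, built from the solution for the minor. The comparison is a one-sided, quantitative version of the cavity heuristic for such programs (see Javanmard et al., 2016).

To cover near-solutions, we reward distance from $\tilde X$. For $0\le\lambda\le N^{-3/4}\log^2N$, let
$$\phi(\lambda)=\max_{X\in\mathcal E_N}\langle W,X\rangle+\lambda\|X-\tilde X\|_F.$$
Let $X=N\rho$ be a measurably chosen maximizer, and $\Sigma=X^{1/2}$. By convexity, $X$ solves $\mathrm{SDP}(W+E)$, where $E$ is a subgradient of the reward and $\|E\|\le\lambda$. Let $d$ and $a$ refer to this cost. Primes denote the same objects for the minor $W^{(i)}$; they are independent of $w$. Put $h=\Sigma'w$.

Given an orthogonal decomposition $\sigma_i=s_1+s_2$ and dyadic $\eta_1,\eta_2\le1$, put $y_r=y(\eta_r)$ and
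$$\mathrm{Err}=\sum_{r=1,2}\Big(|s_r|^2\sqrt{\eta_r}+\Big|\sum_ja_jy_{rj}^2\Big|+\sum_j(1+|a_j|)\,y_{rj}^2\big(\langle\sigma_j,s_r\rangle^2+y_{rj}^2\big)\Big).$$
Define $\mathrm{Err}'$ in the same way from $a'$, $\Sigma'$, a decomposition of $h/|h|$, and its own pair of scales.

**Lemma 6.** *Overwhelmingly, for all these choices,*
$$\phi\ge\phi'+2|h|+(1-C\,\mathrm{Err}')_+-N^{-0.24},\qquad\phi'\ge\phi-2d_i+(1-C\,\mathrm{Err})_+-N^{-0.24}.$$

*Proof.* For $Y$ with rows indexed by $j\ne i$, let
$$\mathcal Q(Y)=2w^TY\sigma_i-\langle Y,(H^{(i)}+[a])Y\rangle.$$
Put $Z=\sum_ry_rs_r^T$. Since $y_r^TH^{(i)}y_r\le w^Ty_r$, (6) gives $\mathcal Q(Z)\ge1-C\,\mathrm{Err}$.

Choose $Y=Z+\Xi$ so that $\sigma_j-Y_j$ is the normalization of $\sigma_j-Z_j$. With $n_j=|\langle\sigma_j,Z_j\rangle|+|Z_j|^2$, we have $|\Xi_j|\le2n_j$ and $|\langle\Xi_j,Z_j\rangle|\le4n_j^2$. Also $w\sigma_i^T-H^{(i)}Z=\sum_r\eta_ry_rs_r^T$. Expanding $\mathcal Q$ therefore gives
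$$\mathcal Q(Y)\ge\mathcal Q(Z)-C\sum_j(1+|a_j|)n_j^2-\sum_r\eta_r^2|y_r|^2|s_r|^2\ge1-C\,\mathrm{Err}.$$

Delete row $i$ of $\Sigma$ and subtract $Y$ from the other rows. By (1) and convexity of the reward, the objective decreases by at most
$$2d_i-W_{ii}-\mathcal Q(Y)+\lambda(1+\|Y\|_F^2).$$
The rewards of the full problem and of the minor differ by at most $C\lambda\sqrt N$ on corresponding matrices, and $\|Y\|_F^2\le CN^{1/5}$. Using either this $Y$ or $Y=0$ gives the second inequality.

For the first, construct $Y$ in the same way from the primed data, with $\sigma_j'+Y_j$ the normalization of $\sigma_j'+Z_j$. Append the row $h/|h|$ to $\Sigma'+Y$. By (1), the gain is at least $2|h|+\mathcal Q'(Y)$, up to the same errors. ∎

*Proof of Theorem 1, item 2.* Let $i$ be uniform and independent of $W$. For any deterministic $\lambda$, Proposition 1 and (9) give
$$d_i=2+\tfrac12\mathcal C(\tilde\rho^{(i)})+o_P(\sqrt\varepsilon).\tag{18}$$

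*Step 1: choice of $\lambda$.* Let $\lambda_l=lN^{-3/4}$ for $1\le l\le\log^2N$, and let $R_l=\|\rho-\tilde\rho\|_F+\sqrt\varepsilon$ at $\lambda=\lambda_l$. This sequence is nondecreasing and lies in $[\sqrt\varepsilon,3]$, so it doubles $O(\log N)$ times. Hence there is a deterministic $l\ge2$ with $\mathbb P(R_l>2R_{l-1})\to0$.

Fix $\lambda=\lambda_l$, and put $R=R_l$, $B=\rho'-\tilde\rho^{(i)}$ and $R'=\|B\|_F+\sqrt\varepsilon$. By Lemma 6 and (18), with probability tending to one,
$$N^{1/4}\|B\|_F\ge\phi'(\lambda_l)-\phi'(\lambda_{l-1})\ge\phi(\lambda_l)-\phi(\lambda_{l-1})-8\ge N^{1/4}(R_{l-1}-\sqrt\varepsilon)-8.\tag{19}$$
In particular $R\le3R'$. It suffices to show that $\|B\|_F=o_P(\sqrt\varepsilon)$. Indeed, by maximality at $\lambda_{l-1}$, every $X$ in the theorem satisfies
$$\|X/N-\tilde\rho\|_F\le R_{l-1}-\sqrt\varepsilon+N^{1/25-1/4},$$
and (19) then makes this $o_P(\sqrt\varepsilon)$.

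*Step 2: an upper tail.* Fix $c_0,t>0$. On minors satisfying our overwhelming bounds and $\|B\|_F\ge c_0\sqrt\varepsilon$, we claim that, for large $N$,
$$\mathbb P\big(\mathcal C(B)>t\|B\|_F\ \big|\ W^{(i)}\big)\ge c(t)>0.\tag{20}$$
The diagonal entries of $B$ are $O(1/N)$, and $(B^2)_{jj}\le C(\|\rho'\|+\varepsilon)/N=o(\|B\|_F^2)$. A multilinear form of fixed degree and unit variance whose maximal influence vanishes has asymptotically the same distribution function as its Gaussian version (Mossel et al., 2010). So we may take $w$ Gaussian.

Since $B\succeq-C\varepsilon$ and $\varepsilon=o(\|B\|_F)$, every subsequential limit of $\mathcal C(B)/\|B\|_F$ has the form $\beta_0\zeta_0+\sum_{j\ge1}\beta_j(\zeta_j^2-1)$. Here the $\zeta_j$ are independent standard Gaussians, all $\beta_j\ge0$, and the variance is $2$. Such a variable is unbounded above, which proves (20).

Lemma 6 gives $d_i\ge|h|-o(1)$, while $|h|^2=|w|^2+\mathcal C(\rho')$. By (18) and (20), this forces $R'=o_P(1)$. Hence $R=o_P(1)$ and
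$$|h|=1+\tfrac12\mathcal C(\rho')+o_P(R').\tag{21}$$

*Step 3: the error terms.* Let $\mathcal K^2$ be the sum, over dyadic $\eta\le1$, of the empirical variance of the entries $(G^{(i)}(\eta)^2)_{jj}$, $j\ne i$. Differentiate (4), for the minor, by Cauchy's formula. Up to an error $\lesssim\sqrt\varepsilon$, each centered entry is a centered quadratic form of variance at most $CN^{-1}\eta^{-5/2}=C(\varepsilon/\eta)^{5/2}$. So $\mathcal K=O_P(1)$, and $\mathcal K$ depends only on the minor. We show that, with probability tending to one,
$$\mathrm{Err}\le C(1+\mathcal K)R,\qquad\mathrm{Err}'\le C(1+\mathcal K)R'.\tag{22}$$

Split $\rho=\rho_1+\rho_2$ according to whether its eigenvalues are below or above $R^{3/2}$. Split $\sigma_i$ by the same spectral projections. Take $\eta_1\in[R^2,2R^2)$ and $\eta_2\in[R^{3/2},2R^{3/2})$. Since $\|\rho\|_F\le CR$,
$$\operatorname{tr}\rho_2\le CR^{1/2},\qquad\|\rho_1^2\|_F\le CR^{5/2}.$$
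We bound the terms of $\mathrm{Err}$ in turn, applying Markov's inequality to averages over $i$.

(a) We have $\sqrt{\eta_1}\le2R$, and $|s_2|^2\sqrt{\eta_2}$ has average $O(R^{5/4})$.

(b) Put $u=a-\bar a\mathbf 1$. By Lemma 1, $\sum_{j\ne i}G_{ij}^2u_j$ equals $\frac1N\operatorname{tr}(G^2[u])$ up to an error whose root mean square is $\prec\varepsilon$. By (3) and Cauchy–Schwarz, this trace is at most $C(1+\mathcal K)\sqrt\varepsilon$ in modulus. Also $|\bar a||y_r|^2\le C\sqrt\varepsilon$. This bounds $|\sum_ja_jy_{rj}^2|$.

(c) By Proposition 1, the indices with $|a_j|>1$ contribute $\prec\varepsilon^2\cdot\delta N\varepsilon=\delta\sqrt\varepsilon$ to the last sum. Also $\sum_jy_{rj}^4\le CN^{-3/5}$.

(d) It remains to bound $\sum_jy_{rj}^2b_{rj}^2$, where $b_r=\Sigma s_r=N\rho_re_i$. By (14) and (6), this is at most
$$C\|y_r\|_\infty^2\,b_r^TH_+b_r+C|b_r|^2/(N\sqrt{\eta_r}).$$
Here $\|y_r\|_\infty^2\prec1/(NR)$, and $b_r^TH_+b_r$ has average at most $CNR\varepsilon$. So the first term has average $\prec\varepsilon$. For $r=2$, the second term has average $O(R^{5/4})$. For $r=1$, apply item 2 of Lemma 3 to $\rho_1^2/(CR)^2$. It shows that $|b_1|^2/N=N(\rho_1^2)_{ii}\le CR^2$ for all but a fraction $o_P(1)$ of the indices.

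This proves the first half of (22). For the second, make the same choices with $\rho'$ and $R'$, and average over $w$ instead of $i$. Now $b_r=N\rho_r'w/|h|$, and after removing the factor $|h|^{-2}\to1$ the means in (a) and (d) obey the same bounds. Item (c) is unchanged. In (b), Hanson–Wright and (11) bound the fluctuation by $O_\prec(\varepsilon)$. In (d) with $r=1$, the form $Nw^T\rho_1'^2w$ has mean $O(R'^2)$ and standard deviation $O(R'^{5/2})$.

*Step 4: conclusion.* Adding the two inequalities of Lemma 6 and using (22) gives $d_i\ge1+|h|-C(1+\mathcal K)R'$. By (18) and (21), with probability tending to one,
$$\mathcal C(B)\le C(1+\mathcal K)(\|B\|_F+\sqrt\varepsilon).$$
Suppose that $\|B\|_F\ge c_0\sqrt\varepsilon$ with probability bounded below along a subsequence. Since $\mathcal K$ is tight and depends only on the minor, this contradicts (20). Hence $\|B\|_F=o_P(\sqrt\varepsilon)$. ∎

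### 3.4. Rank of the solution

From now on $\lambda=0$. Two more lemmas are needed.

**Lemma 7.** *With probability tending to one, $\min_id_i\ge2-N^{-1/21}$.*

*Proof.* Suppose $d_i\le2$. Extend $X'$ by a unit vector orthogonal to all its rows. By Lemma 6, the result is within $5$ of the optimum. By Theorem 1, $\|\rho\|_F+\|\rho'\|_F\le C\sqrt\varepsilon$ for all such $i$ at once. Hanson–Wright then gives $|h|-1\prec\sqrt\varepsilon$.

Take $s_2=0$ and $\eta_1=\eta_2=\eta\asymp N^{-1/10}$. By (3) and (16), both error terms are $\prec\sqrt\eta+\sqrt{\varepsilon/\eta}$. Adding the inequalities of Lemma 6 finishes the proof. ∎

Let $P=\sum_{x<L\varepsilon}P_x$.

**Lemma 8.** $\|P[v]P-\tilde\rho\|_F=o_P(\sqrt\varepsilon)$.

*Proof.* Let $f$ be a smooth cutoff as in (7), equal to $1$ on $[-2\varepsilon,2L\varepsilon]$, and put $\Phi=f(H)^2$. Since $\langle[v],\tilde\rho\rangle=2\|v\|_2^2$,
$$\|P[v]P-\tilde\rho\|_F^2\le\|f(H)[v]f(H)-\tilde\rho\|_F^2=\sum_{i,j}v_iv_j\Phi_{ij}^2-4\|v\|_2^2+\|\tilde\rho\|_F^2.$$
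By (8) and (10), it suffices to show that the double sum has mean $\frac47\kappa+o(\varepsilon)$. Its diagonal part is $\lesssim N\varepsilon^4$. By (7) for $f^2$, the rest is $\sum_iv_i\iint r_i\,d\mu\,d\mu$, where
$$r_i=G_{ii}(z)G_{ii}(z')(w^TBw+\chi),$$
$$B=G^{(i)}(z)[v^{(i)}]G^{(i)}(z'),\qquad\chi=\sum_jy_j(z)y_j(z')(v_j-v_j^{(i)}).$$
By (11), $\|B\|_F\lesssim N\varepsilon$. By (2) and Cauchy's formula, the entries $(G^{(i)}(z)G^{(i)}(z'))_{jj}$, $j\neq i$, are constant up to $\lesssim1$. Hence $\frac1N\operatorname{tr}B\lesssim\sqrt\varepsilon$.

Let $\nu$, of total variation $\lesssim\varepsilon^2$, represent $q$ in (7). By (3), up to negligible errors,
$$v_j-v_j^{(i)}=\tfrac12\int G_{ii}(\zeta)\Big(Ny_j(\zeta)^2-1-\sum_ly_l(\zeta)^2\Big)d\nu(\zeta).$$
Insert this in $\chi$. The quadratic sums that appear are $\lesssim N^{1/5}$, with fluctuations $\lesssim1$ by Hanson–Wright. The quartic sum $\sum_jy_j(z)y_j(z')y_j(\zeta)^2$ is $\lesssim N\varepsilon^4$. By polarization and the argument for (5), its fluctuation is $\lesssim N^{-1/10}N\varepsilon^4$. Also $G_{ii}-m\lesssim\varepsilon$ and $m-1\lesssim\sqrt\varepsilon$. Therefore
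$$r_i-c_i-(w^TBw-\tfrac1N\operatorname{tr}B)\lesssim\varepsilon N^{-1/10},$$
where $c_i\lesssim\sqrt\varepsilon$ depends only on the minor.

Multiply by $v_i$ and use the first two bounds of (9). The covariance of the two quadratic forms gives
$$\mathbb E\,v_ir_i=\tfrac1N\mathbb E\langle\tilde\rho^{(i)},B\rangle+O(L^C\varepsilon^{3/2}N^{-1/10}).$$
Integrating and summing over $i$, the mean we seek is $\mathbb E\langle\tilde\rho^{(i)},[v^{(i)}]\rangle+o(\varepsilon)$. By (10), this equals $\frac47\kappa+o(\varepsilon)$. ∎

*Proof of Theorem 2.* The lower bound follows from Theorem 1. By (8), any matrix of rank at most $(1-\alpha)k$ is at Frobenius distance at least $c(\alpha)\sqrt\varepsilon$ from $\tilde\rho$.

For the upper bound we count the nonpositive eigenvalues of $S=H+[a]$, by a decomposition of the type used by Cwikel (1977) for bound states. Call $M$ *negligible* if, for some $c>0$, the matrix $H_+^{-1/2}MH_+^{-1/2}$ is the sum of a matrix of norm at most $N^{-c}$ and a matrix of rank at most $N^{-c}k$. For this it is enough that its squared Frobenius norm be at most $N^{-c'}k$ for some $c'>0$. A sum of $O(\log^2N)$ negligible matrices with a common $c$ is negligible.

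*Step 1: replacing $a$ by $v$.* We may assume $\sqrt\delta\ge N^{-1/25}$. Let $u_j=\min(a_j-v_j-\bar a,\sqrt\delta)$, so that $S\succeq H+[v]+\bar aI+[u]$. Proposition 1 and Lemma 7 give
$$\|u\|_\infty\le\sqrt\delta,\qquad\|u\|_2^2\le C\delta\varepsilon,\qquad|\bar u|\le C\sqrt\delta\,\varepsilon.$$

If $xx'\le\varepsilon$, the right side of (12) for $u-\bar u\mathbf 1$ is $O(\delta k)$. So $P_x[u]P_{x'}$ is negligible.

If $xx'>\varepsilon$, apply Lemma 2 to the level sets of $\pm u$, whose densities are at most $p_t=\min(1,C\delta\varepsilon/t^2)$. This gives
$$\|P_x[u]P_{x'}\|\prec\int_0^{\sqrt\delta}\sqrt{(x+p_t)(x'+p_t)}\,dt\prec\sqrt{\delta xx'}+\sqrt{\delta\varepsilon}\le2\sqrt{\delta xx'}.$$
Hence $[u]$ is negligible.

*Step 2: reducing $[v]$.* Let $\theta=N^{-1/20}$, $s=\|v\|_2$ and $P'=\sum_{x\ge\theta}P_x$. Apply item 1 of Lemma 3 to $\pm\theta v/s$, for which $\ell=2+(1+o(1))\theta^2$. After a correction of rank at most $2N^{1/3}$,
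$$\big\|(H_++\theta^2)^{-1/2}[v](H_++\theta^2)^{-1/2}\big\|\le(1+o(1))\,s/\theta.\tag{23}$$
Since $L\varepsilon\ll\theta^2\ll\theta$, after a correction of the same rank we have
$$\|P[v]P'H_+^{-1/2}\|\le(1+o(1))s.\tag{24}$$

We claim that $[v]-P[v]P-P[v]P'-P'[v]P$ is negligible. Its blocks $x\le x'$ satisfy $x'\ge L\varepsilon$, and either $x\ge L\varepsilon$ or $x'<\theta$.

If $xx'\le\varepsilon\sqrt\theta$, the right side of (12) is $O(k(\theta^{1/4}+L^{-1/4}))$. Otherwise $x\ge\varepsilon\min(L,\theta^{-1/2})$. After the rank correction, (23) then gives
$$\frac{\|P_x[v]P_{x'}\|}{\sqrt{xx'}}\le C\Big(\frac s\theta+\frac s{\sqrt x}+\frac{s\theta}{\sqrt{xx'}}\Big)\le N^{-c}.$$
This proves the claim.

*Step 3: counting.* By Lemma 8, $\|P[v]P-\tilde\rho\|=o(\varepsilon)$ after a correction of rank $o(k)$. Write $b=b_1+b_2$ with $b_1=Pb$. Collecting these estimates and (24), we obtain, on a subspace of codimension $o(k)$,
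$$b^TSb\ge b^T(H-\tfrac57\kappa)b+b_1^T\tilde\rho\,b_1-2\sqrt{\tfrac27\kappa}\;|b_1|\,|H_+^{1/2}b_2|-o(1)\,b^TH_+b.$$
Fix $\alpha\in(0,\frac12)$. Use $2AB\le A^2/(1-\alpha)+(1-\alpha)B^2$ and $H+\tilde\rho-\kappa=(H-\kappa)_++o(\varepsilon)$. The right side is then at least
$$b_1^T\big((H-\kappa)_+-\alpha\kappa-o(1)H_+\big)b_1+\tfrac\alpha2\,b_2^TH_+b_2.$$
This form is positive definite on the spectral subspace $\{H\ge(1+2\alpha)\kappa\}$. By (8), $S$ has at most $((1+2\alpha)^{3/2}+o(1))k$ nonpositive eigenvalues. Every solution has its range in $\ker S$, and $\alpha$ is arbitrary. ∎

The same count holds for $S+M$ whenever $M$ is symmetric and negligible.

### 3.5. The Max-Cut relaxation

*Proof of Theorem 3.* Let $\xi_{ij}=-1$ on edges and $+1$ on non-edges, with independent signs on the diagonal. Put $\hat W=W-N^{-1/2}\mathbf1\mathbf1^T$. The program $\mathrm{GW}(\mathsf G)$ has the same solutions as $\mathrm{SDP}(\hat W)$, and
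$$8\,\mathrm{GW}(\mathsf G)=N^2-\sum_{i,j}\xi_{ij}+\sqrt N\,\mathrm{SDP}(\hat W).$$

The law of $W$ is invariant under conjugation by diagonal sign matrices. Averaging over the signs, we see that with probability tending to one some solution of $\mathrm{SDP}(W)$ has mean row $\bar\sigma$ with $N|\bar\sigma|^2\le\log N$. By Theorem 1, $\|\Sigma^T\Sigma\|=o(N)$.

Put $b=(I-\Sigma^T\Sigma/N)^{-1}\bar\sigma$ and normalize the vectors $\sigma_j-b$. The new rows are $\sigma_j-b+\langle\sigma_j,b\rangle\sigma_j+O(|b|^2)$, so their sum is $O(\log N)$. By (1), the loss in $\langle W,X\rangle$ is at most $C|b|^2\sum_j(d_j+3)\le C\log N$. Thus
$$0\le\mathrm{SDP}(W)-\mathrm{SDP}(\hat W)\le C\log N.\tag{25}$$
Since $\sum\xi_{ij}=O_P(N)$, the expansion of the value follows from Theorem 1.

Let $X=\Sigma\Sigma^T$ be any solution for $\hat W$, with multipliers $\hat d$. By (25), item 2 of Theorem 1 applies to $X$. This gives the lower bound on the rank, and also $\|X\|=o(N)$.

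For the upper bound, (16) and (25) give $\|S\Sigma\|_F^2\le\|S\|\langle S,X\rangle\le N^{1/3}$. With $b_0=N^{-1/2}\sum_j\sigma_j$, stationarity reads
$$(\hat d_j-d_j)\sigma_j+b_0=-(S\Sigma)_j.$$
Projecting orthogonally to $\sigma_j$ and summing gives $(N-\|X\|)|b_0|^2\le N^{1/3}$. Hence $|\hat d-d|^2\le CN^{1/3}$. By (13) and (25), $[\hat d-d]$ is negligible. Since $[\hat d]-\hat W\succeq S+[\hat d-d]$, its kernel has dimension at most $(1+o_P(1))k$. This kernel contains the range of $X$. ∎

## Appendix A. Proof of Lemma 1

*Preliminaries.* Let $M(z,z')$ be the matrix in the lemma, and put $\Lambda_0=N^{-1/5}(\varepsilon/\eta')^{1/4}$. Primes now refer to $z'$. We have
$$\Psi,\Psi'\lesssim\varepsilon\lesssim N^{-1/10}\Lambda_0,\qquad N\Psi^2\Psi'^2\lesssim N^{-1/5}\Lambda_0^2.\tag{A.1}$$

Let $\Lambda$ be the largest norm among the real and imaginary parts of $M(\zeta,\zeta')$, for $\zeta\in\{z,\pm\mathrm i\eta\}$ and $\zeta'\in\{z',\pm\mathrm i\eta'\}$. We may assume $\Lambda\ge\Lambda_0$. The estimates below hold for all these pairs simultaneously. We may therefore rename the pair attaining $\Lambda$ as $(z,z')$, and call $M$ the real symmetric matrix attaining it.

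By the comparison stated after Lemma 1, every unit $u\perp\mathbf1$ satisfies
$$\|G[u]G'\|_F^2\lesssim\frac{\Lambda+\sqrt{\eta\eta'}}{\eta\eta'}\lesssim N\Lambda\Lambda_0.\tag{A.2}$$

The product $GG'$ is a divided difference of $G$. Use the resolvent identity if $|z-z'|\ge\eta'/2$, and Cauchy's formula otherwise. Then (2) and (3) show that $(GG')_{jj}$ equals a constant of size $\lesssim\eta'^{-1/2}$ up to an error $\lesssim\Psi/\eta'$, and that $(GG'-G^{(i)}G'^{(i)})_{jj}\lesssim\Psi^2/\eta'$ for $j\ne i$.

*Reduction to leave-one-out forms.* Let $\varphi_i=y\circ y'-\mathbb E_i(y\circ y')$. By (A.1), $|\varphi_i|^2\lesssim N^{-1/5}\Lambda_0^2$. For a unit $u\perp\mathbf1$, coordinate $i$ of $(G\circ G'-mm'I)u$ equals
$$(G_{ii}G'_{ii}-mm')u_i+G_{ii}G'_{ii}\Big(\varphi_i^Tu+\tfrac1N\operatorname{tr}(G^{(i)}[u]G'^{(i)})\Big).$$
Put $c_u=\frac1N\operatorname{tr}(G[u]G')\lesssim N^{-1/2}\Psi/\eta'$. The displayed expression equals $mm'c_u+G_{ii}G'_{ii}\varphi_i^Tu$ up to an error $\lesssim\varepsilon(|u_i|+N^{-1/2})$. The projection $\Pi$ removes the constant, so
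$$|Mu|^2\lesssim\varepsilon^2+\sum_i|\varphi_i^Tu|^2.\tag{A.3}$$

*Removing one index.* Let $\Pi_i$ be the projection on $\{\mathbf1,e_i\}^\perp$. Let $M_i$ be the corresponding real or imaginary part of $\Pi_i(G^{(i)}\circ G'^{(i)}-mm'I)\Pi_i$. It is independent of $w$. By (3), $\Pi_iM\Pi_i-M_i$ is the real or imaginary part of $\Pi_iJ_i\Pi_i$, where
$$J_i=G_{ii}[y]G'[y]+G'_{ii}[y']G[y']-G_{ii}G'_{ii}(y\circ y')(y\circ y')^T.$$
We have $\|J_i\|\lesssim\varepsilon$. The matrix $\Pi-\Pi_i$ projects on $\Pi e_i$, and $|Me_i|\lesssim\Psi+\sqrt N\Psi\Psi'$. Hence
$$\|M-M_i\|\lesssim N^{-1/10}\Lambda_0.\tag{A.4}$$
As this holds for all the pairs, (A.2) also holds for the minor, for $u$ in the range of $\Pi_i$.

Now let $u\perp\mathbf1$ be a unit eigenvector of $M$. Then $|(M-\Pi_iM\Pi_i)u|\le C\Lambda|u_i|$ and $|(\Pi-\Pi_i)u|\le C|u_i|$.

Since $y=g/G_{ii}-e_i$, (A.2) gives $\sum_i|G'[u]y|^2\lesssim N\Lambda\Lambda_0$, and likewise with $z$ and $z'$ exchanged. So the first two terms of $J_i$ contribute $\lesssim\varepsilon^2N\Lambda\Lambda_0$ to $\sum_i|J_iu|^2$. The third contributes $\lesssim N(N\Psi^2\Psi'^2)^2\lesssim N^{1/5}\Lambda_0^2$. Altogether,
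$$\sum_i|(M-M_i)u|^2\lesssim N^{1/5}\Lambda^2.\tag{A.5}$$

*Averaging.* Let $n(t)$ be the number of eigenvalues of $M$ of modulus at least $t$, and put $\gamma=\Lambda/(20\log N)$. Since $1\le n(t)\le N$ for $t\le\Lambda$, there is $t\in[\Lambda/2,\Lambda]$ with $n(t-2\gamma)\le2n(t)$.

Let $Q_i$ be the spectral projection of $M_i$ on the eigenvalues of modulus at least $t-\gamma$. By (A.4) and Weyl's inequality, its rank is at most $2n(t)$.

All eigenvectors $f$ of $M_i$ can be chosen independently of $w$. Hanson–Wright therefore gives $|f^T\varphi_i|\prec N^{-1}\|G^{(i)}[f]G'^{(i)}\|_F$ for all of them at once. By (A.2) for the minor,
$$\sum_i|Q_i\varphi_i|^2\lesssim n(t)\Lambda\Lambda_0.$$

Let $u$ run over the $n(t)$ orthonormal eigenvectors of $M$ counted by $n(t)$. Each satisfies $|(I-Q_i)u|\le|(M-M_i)u|/\gamma$. Sum (A.3) over these vectors, and use Bessel's inequality and (A.5):
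$$n(t)\frac{\Lambda^2}4\lesssim n(t)\varepsilon^2+\sum_i|Q_i\varphi_i|^2+\frac{\max_i|\varphi_i|^2}{\gamma^2}\sum_u\sum_i|(M-M_i)u|^2\lesssim n(t)\Lambda\Lambda_0.$$
Thus $\Lambda\lesssim\Lambda_0$. Uniformity in $z,z'$ follows from a polynomially fine net. ∎
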